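# The linear decision tree complexity of point location

Claude

*Autonomous unpublished manuscript*

**Abstract.** A point can be located in any arrangement of $n$ hyperplanes in $\mathbb R^d$ with $O(d\log n)$ linear tests, deterministically and with an absolute constant. Together with a new lower bound, this shows that the worst-case complexity is $\Theta(\min\{n,d\log n\})$ for all $n,d\ge2$. As consequences, Knapsack on $N$ real numbers has linear decision tree complexity $\Theta(N^2)$, matching the 1978 lower bound of Dobkin and Lipton, and 3SUM and sorting $X+Y$ have complexity $\Theta(N\log N)$.

## 1. Introduction

The odds-on trees of Bose et al. [3] answer geometric queries as fast as the best linear decision tree, up to constants that depend on the dimension. We determine how fast the best tree is, including its dependence on the dimension, for point location in a hyperplane arrangement. Every problem solvable by a finite linear decision tree reduces to this one.

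Fix linear forms $a_1,\dots,a_n$ on $\mathbb R^d$. A *linear decision tree* adaptively asks for the signs of linear forms at an unknown $x\in\mathbb R^d$. It must output $\operatorname{sign}a_j(x)\in\{-,0,+\}$ for every $j$. Let $D(n,d)$ be the least depth that suffices for every family of $n$ forms. Affine problems are covered by passing to $(x,1)\in\mathbb R^{d+1}$. Only queries are counted, and we make no claims about running time or storage. All implied constants are absolute.

### Previous results

Counting cells gives $D(n,d)=\Omega(d\log(n/d))$. Meyer auf der Heide [15] gave a tree of polynomial depth for Knapsack, and Meiser [14] achieved depth $\operatorname{poly}(d)\log n$ for all arrangements. Ezra and Sharir [8] reduced the factor to $\tilde O(d^2)$. The best previous bounds are the following.

* For arbitrary forms, Hopkins, Kane, Lovett and Mahajan [11] gave *randomized* trees. Their depth is $O(d\log^2d\,\log n)$ with bounded error. With zero error, their expected depth is $O(d\log^2d\,\log n)+d\,2^{O(\sqrt{\log d\log\log d})}$. We know of no earlier deterministic bound with subquadratic dependence on $d$.
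* For integer coefficients bounded by $W$, Kane, Lovett and Moran [12] gave deterministic depth $O(d\log(dW)\log n)$. Their bounds for $k$-SUM and zero-weight triangle are still the ones quoted in 2026 [1].

### New results

**Theorem 1.** *For all $n,d\ge2$,*
$$D(n,d)=\Theta(\min\{n,\ d\log n\}).$$

In particular, the counting bound is attained whenever $n\ge d^{1+\Omega(1)}$, but it is not always attainable. For $n=d\log d$ it gives $d\log\log d$, whereas some arrangements need $\Omega(d\log d)$ queries.

For integer forms, simple queries suffice.

**Theorem 2.** *If the coefficients are integers of absolute value at most $W$, where $W\ge2$, there is a deterministic tree of depth $O(d\log(n\log W))$ whose queries have the form $a_i-ca_j$ with $c\in\mathbb R$.*

Applying Theorem 2 to the natural arrangements gives the following depths.

| Problem | Previous [12] | New | Variables per query |
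|---|---|---|---|
| Knapsack and Subset Sum, $N$ reals | $O(N^2\log N)$ | $O(N^2)$ | unrestricted |
| $k$-SUM, $N$ reals | $O(kN\log^2N)$ | $O(kN\log N)$ | $2k$ |
| Sorting $X+Y$, $N$ reals each | $O(N\log^2N)$ | $O(N\log N)$ | 8 |
| Zero-weight triangle, $M$ edges | $O(M\log^2M)$ | $O(M\log M)$ | 6 |

The Knapsack bound matches the $\Omega(N^2)$ bound of Dobkin and Lipton [7]. The next two rows match the standard $\Omega(N\log N)$ bounds, for fixed $k$. Our queries have real coefficients, while those of [12] have small integer coefficients.

Theorem 1 also lets a learner label a sample of $n$ points with $O(d\log n)$ membership queries. By the standard sample bound [2], homogeneous halfspaces can therefore be learned under any distribution, with error $\eta$ and failure probability $\gamma$, from unlabeled examples and $O(d\log((d+\log(1/\gamma))/\eta))$ membership queries. The bound in [11] is $O(d\log^2d\,\log(d/(\eta\gamma)))$.

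In the distribution-sensitive setting of [3], we obtain an explicit dependence on the dimension.

**Corollary.** *Partition $\mathbb R^d$ into finitely many convex cells, each defined by at most $f\ge2$ affine inequalities, with probabilities $p_i$ and entropy $H$. Some tree locates every point of cell $i$ with $O(d\log(f/p_i))$ queries. Its expected depth is $O(d(H+\log f))$.*

*Proof.* Order the cells by decreasing probability, so that $i\le1/p_i$. For $k=f,f^2,f^4,\dots$, locate $x$ among the at most $k^2$ hyperplanes defining the first $k$ cells. Stop when its cell is found, which happens with $k\le\max\{f,i^2\}$. The costs $O(d\log k)$ form a geometric series. ∎

### Method

As in [12], we repeatedly sample forms, learn about their values, and infer the signs of many others. We charge most queries to a single potential that counts the remaining possibilities, following Fredman [9] and Chan and Zheng [4]. For integer forms this is enough, because only a bounded range of ratios $a_i(x)/a_j(x)$ matters (Section 3).

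For real forms the relevant ratios can have arbitrary orders of magnitude, and comparing them can reveal too much irrelevant information. We handle this in three steps.

1. We fix one insertion order that is good for all inputs. We show that the best bases for all its prefixes can be chosen from only $n^{O(d)}$ sequences (Section 4).
2. We weight each set of inputs exponentially in its number of independent scales. Near-ties between independent scales then have negligible weight (Section 5).
3. When no query is guaranteed to reduce the potential, one query can certify the dominant scale of a $1/d$ fraction of the forms (Section 6).

Section 7 assembles the upper bound, and Section 8 proves the lower bound.

## 2. Preliminaries

For the upper bounds, assume that all forms are nonzero, that $a_1,\dots,a_d$ are independent, and that $n$ exceeds a large absolute constant. If the rank is less than $d$, keep a column basis of the coefficient matrix. This preserves the set of value vectors $(a_j(x))_j$. Put
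$$\delta=n^{-5},\qquad \varepsilon=n^{-4}.$$

**Degenerate inputs.** Let $\Omega=\{x:a_j(x)\ne0\text{ for all }j\}$. It suffices to build a tree that is correct on $\Omega$ and uses binary queries "$q(x)\ge0$?". Given such a tree, choose $v$ at which no $a_j$ and no nonzero query vanishes. The sign of $q(x)$ determines the signs of $q(x\pm\eta v)$ for small $\eta>0$, so we can simulate the tree on both perturbed points. The two outputs disagree at $j$ exactly when $a_j(x)=0$. This at most doubles the depth.

Throughout, $K\subseteq\Omega$ is the *current region*, consisting of the inputs consistent with the answers so far. Write
$$y_j=|a_j(x)|,\qquad u_j=\ln y_j.$$
Once the sign of $a_j$ is known, $y_j$ is a linear form on $K$.

**Bases.** A *basis* is a set $B$ of $d$ indices whose forms are independent. Write
$$a_j=\sum_{i\in B}c^B_{ji}a_i,\qquad z^B_j=\sum_{i\in B}|c^B_{ji}|\,y_i\ \ge y_j .$$
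We say that $B$ *$\kappa$-covers* $j$ at $x$ if $z_j^B\le\kappa y_j$. We use three standard facts.

* **(F1)** If $B$ $\kappa$-covers every element of a basis $B'$, then $z_j^B\le\kappa z_j^{B'}$ for all $j$. This is the triangle inequality.
* **(F2)** Given positive numbers $\hat y_j$, let $B$ maximize $|\det(a_i)_{i\in B}|/\prod_{i\in B}\hat y_i$ among the bases contained in $S$. Then $|c^B_{ji}|\hat y_i\le\hat y_j$ for all $j\in S$ and $i\in B$. This is Cramer's rule.
* **(F3)** Any $M$ affine functions on $\mathbb R^d$ realize at most $(2M+1)^d$ sign vectors.

Given vectors $v_j$, we say that $T$ *spans* $j$ if $v_j=\sum_{i\in T}\lambda_iv_i$ with all $|\lambda_i|\le1$. The next lemma is the usual sample compression argument [13].

**Lemma 3.** *Let $\mu$ be a probability measure on a finite set $J$. Let $v_j$, for $j\in J'\subseteq J$, lie in a $d$-dimensional space, and let $m\ge0$. Take a sample $R$ of $M=100\lceil d+m\rceil$ independent draws from $\mu$. With probability at least $1-2^{-m}$, some linearly independent $T\subseteq R\cap J'$ spans all of $J'$ except a set of measure at most $1/16$.*

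*Proof.* Among the sampled vectors, a maximum-volume basis of their linear hull spans all of $R\cap J'$, by Cramer's rule. There are at most $\sum_{r\le d}\binom Mr\le100^d\,1.01^M$ choices for its positions in the sample. Fix these positions and their values. If the unspanned set has measure above $1/16$, the other draws all avoid it with probability at most $(15/16)^{M-d}$. The failure probability is therefore at most $107^d\,0.947^M\le2^{-m}$. ∎

## 3. Integer forms: proof of Theorem 2

Let $\Delta=(dW)^d$. When $a_j$ is written as a combination of independent forms of the family, each nonzero coefficient has absolute value in $[1/\Delta,\Delta]$.

Let $\Lambda$ be the least multiple of $\varepsilon$ that is at least $2\ln(n\Delta)$. Up to sign, we query only the forms $a_j$ and $a_i\pm e^{k\varepsilon}a_j$, for integers $k$ with $|k\varepsilon|\le\Lambda$. By (F3), their signs divide $\Omega$ into $N=(n\log W)^{O(d)}$ cells. The region $K$ is always a union of cells.

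Suppose that $K$ is divided into an ordered list of outcomes, and that each boundary between outcomes can be tested by one query. Test the two boundaries of the median outcome, where outcomes are weighted by their numbers of cells. Either we identify the outcome, or the number of cells in $K$ is at least halved, and we repeat. Each such search costs $O(1)$ queries, apart from $O(\log N)$ queries over the whole execution.

In each round we choose a set $R$ of at most $200d$ forms of unknown sign, as specified below. We query their signs and insertion-sort their values $u_i$. For each consecutive pair, we either locate the difference in an interval of length $\varepsilon$ or learn that it is at least $\Lambda$. This takes $O(d)$ searches. The gaps of size at least $\Lambda$ divide $R$ into *blocks*. On the resulting region $K'$, each ratio $y_i/y_{i'}$ within a block varies by a factor of at most $e^{200d\varepsilon}\le1+1/(8d)$.

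*Claim.* Let $x\in K'$ and $v_j=a_j/a_j(x)$. If an independent set $T\subseteq R$ spans $j$, then $a_j$ has constant sign on $K'$.

To prove this, write $v_j=\sum\lambda_iv_i$ and discard the zero terms. Evaluating at $x$ gives $\sum\lambda_i=1$. Let $T_1$ be the part of $T$ in the highest block that $T$ meets. Fix $p\in T_1$ and $x'\in K'$, and put $\rho=v_p(x')>0$. For $i\in T_1$ we have $|v_i(x')/\rho-1|\le1/(8d)$. For $i\notin T_1$, the gap and the coefficient bounds give
$$|\lambda_iv_i(x')|\le n^{-2}|\lambda_p|\rho\le n^{-2}\rho.$$
Taking $x'=x$ here shows that $\sum_{i\in T_1}\lambda_i\ge1-d/n^2$. Hence $v_j(x')/\rho\ge1-2d/n^2-1/8>0$, which proves the claim.

To choose $R$, fix one point $x$ in each cell. Apply Lemma 3 to the vectors $a_j/a_j(x)$, with $m=d$ and the uniform measure on the forms of unknown sign. By averaging, some $R$ satisfies the conclusion for all but a $2^{-d}$ fraction of the cells in $K$.

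If $K'$ contains a cell for which the conclusion holds, then $15/16$ of the unknown signs become known. Otherwise the number of cells drops by a factor $2^d$. So there are $O(\log n+(\log N)/d)$ rounds, and the depth is $O(d\log n+\log N)$. ∎

## 4. Real forms: a fixed partition of the inputs

### Charts

**Lemma 4.** *The set $\Omega$ can be partitioned into $n^{O(d)}$ sets, called charts, with the following properties. On each chart the signs of all $a_j$ are constant. Moreover, there are a basis $B^*$, a map $k:[n]\to B^*$ and constants $b_j$ such that $\hat u_j=u_{k(j)}+b_j$ satisfies $0\le u_j-\hat u_j\le\delta$ throughout the chart.*

*Proof.* Assign to each $x$ a basis $B^*$ given by (F2), with $\hat y=y$ and $S=[n]$. There are at most $n^d$ choices. For every $j$, the largest term $|c^{B^*}_{ji}|y_i$ lies in $[y_j/d,\,y_j]$. Subdivide by the signs of the forms $a_j$ and $a_j\pm e^{r\delta}c^{B^*}_{ji}a_i$, for $0\le r\le\lceil\delta^{-1}\ln d\rceil+1$. On each part, every $j$ has fixed $i$ and $r$ with $y_j/(|c_{ji}^{B^*}|y_i)\in[e^{r\delta},e^{(r+1)\delta}]$. The number of parts is $n^{O(d)}$ by (F3). ∎

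On a fixed chart, regard each $\hat u_j$ as an affine function of $U=(u_i)_{i\in B^*}\in\mathbb R^d$, and put $\hat y_j=e^{\hat u_j}$. For any basis $B$,
$$\ln\frac{|\det(a_i)_{i\in B}|}{\prod_{i\in B}\hat y_i}=\beta(B)-\alpha(B)\cdot U. \tag{1}$$
Here $\beta(B)$ is a constant, and the *type* $\alpha(B)$ is a nonnegative integer vector with sum $d$. There are at most $4^d$ types. Order the bases of each type by decreasing $\beta$, breaking ties in a fixed way.

A basis is *optimal for $S$ at $U$* if it maximizes (1) among the bases in $S$. Some optimal basis is the first of its type in $S$.

We say that $B$ *dominates* $j$ at $U$ if $|c^B_{ji}|\hat y_i\le\hat y_j$ for all $i\in B$. In that case $B$ $2d$-covers $j$ at the corresponding input. By (F2), an optimal basis for $S$ dominates all of $S$.

### One order for all inputs

Let $L=\lceil\log_2 4n\rceil$, and give the indices $1,\dots,d$ level $L$.

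**Lemma 5.** *The indices $j>d$ can be given levels $\ell_j\in\{0,\dots,L-1\}$ with the following property. Let $S_\ell$ be the set of indices of level at least $\ell$. For every $x\in\Omega$ there are integers $h_j\in[\ell_j,L]$ such that some basis in $S_{h_j}$ $2d$-covers $j$ at $x$, and*
$$\sum_{j>d}4^{\ell_j-h_j}=O(d\log n).$$

*Proof.* Choose the levels independently with law $\pi(\ell)=2^{-\ell-1}$, for $\ell\ge0$. With probability at least $3/4$ they are all below $L$. As in [5, 6], we compare with a sparser sample. Its law is $\pi'(0)=3/4$ and $\pi'(\ell)=2^{-\ell-2}$ for $\ell\ge1$.

Fix a chart. For a sequence of bases $\mathbf B=(B_0,\dots,B_L)$, let $E_{\mathbf B}$ be the event that each $B_\ell$ is the first basis of its type contained in $S_\ell$. At most $4^{d(L+1)}$ of these events hold at once.

Given $\mathbf B$ and $U$, let $h_j$ be the largest $\ell$ such that $B_\ell$ dominates $j$ at $U$, or $0$ if there is none. Domination is a conjunction of affine inequalities in $U$. By (F3), the vector $h$ therefore takes only $n^{O(d)}$ values for each $\mathbf B$.

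For fixed $\mathbf B$ and $h$, put $\varphi_j(\ell)=\mathbf 1[\ell\le h_j]\exp(4^{\ell-h_j}/8)$. We claim that
$$\mathbb E_\pi\Big[\mathbf 1_{E_{\mathbf B}}\prod_{j>d}\varphi_j(\ell_j)\Big]\le3^{d(L+1)}\Pr_{\pi'}[E_{\mathbf B}]. \tag{2}$$
The left side is the measure of $E_{\mathbf B}$ under the product of the measures $\nu_j=\varphi_j\pi$. Replace the $\nu_j$ by $\pi'$ one at a time.

If $j$ belongs to some $B_\ell$, use the pointwise bound $\nu_j\le3\pi'$. For any other $j$, the indicator of $E_{\mathbf B}$ is nonincreasing in $\ell_j$. It then suffices to show that $\nu_j([0,r])\le\pi'([0,r])$ for all $r$, and we may assume $r\le h_j$. Since $e^s\le1+2s$ on $[0,1]$,
$$\nu_j([0,r])\le1-2^{-r-1}+\frac14\sum_{\ell\le r}2^{-\ell-1}4^{\ell-r}\le1-2^{-r-2}=\pi'([0,r]).$$
This proves (2).

Sum the random variable in (2) over all charts, all $\mathbf B$, and all corresponding $h$. The expectation of the sum is at most $n^{O(d)}12^{d(L+1)}=n^{O(d)}$. By Markov's inequality, we can fix levels below $L$ for which the sum is $n^{O(d)}$.

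Now take any $x$. Choose each $B_\ell$ to be optimal for $S_\ell$ and first of its type there. Then $E_{\mathbf B}$ holds and $h_j\ge\ell_j$ for all $j$. Thus $\exp(\frac18\sum_j4^{\ell_j-h_j})$ is one term of the sum, and the lemma follows. ∎

Renumber the forms by nonincreasing level, so that every $S_\ell$ is a prefix $[t]$.

### Atoms

**Lemma 6.** *The charts can be subdivided into a total of $n^{O(d)}$ sets, called atoms, with the following property. For every atom, every $t\in[d,n]$ and every $j$, there are an index $p$ and a constant $c>0$ such that*
$$\frac{c\,y_p}{2d}\le z^B_j\le2d\kappa\,c\,y_p \tag{3}$$
*whenever $x$ lies in the atom and $B\subseteq[t]$ is a basis that $\kappa$-covers $[t]$ at $x$.*

*Proof.* Fix a chart. We count linear regions by their slopes, as is standard for tropical polynomials. For each $U$ and $t$, choose a basis $B_t(U)$ optimal for $[t]$. Group the points by the vector $\sum_t\alpha(B_t(U))$, which has at most $(nd+1)^d$ values.

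Let $U$ and $U'$ be in the same group. Sum (1) over the bases $B_t(U)$, and subtract the sum over the bases $B_t(U')$. The result is a constant function, nonnegative at $U$ and nonpositive at $U'$, so it is zero. Hence every $B_t(U)$ is also optimal at $U'$. We may therefore use a single sequence $(B_t)$ on each group.

Subdivide further so that, for all $t$ and $j$, a fixed index $p$ maximizes $|c^{B_t}_{ji}|\hat y_i$ over $i\in B_t$. By (F3) this multiplies the number of parts by $n^{O(d)}$. With $c=|c^{B_t}_{jp}|$ we have $cy_p\le z_j^{B_t}\le2dcy_p$. Finally, $B_t$ $2d$-covers $B$, and $B$ $\kappa$-covers $B_t$. Two applications of (F1) give (3). ∎

## 5. The potential

A *piece* is a nonempty subset $P$ of an atom. Form a graph on $[n]$ by joining $i$ and $j$ when $u_i-u_j$ varies by at most $\delta$ on $P$. Let $r(P)$ be its number of components. By Lemma 4, $r(P)\le d$. If $i$ and $j$ are in the same component, then $u_i-u_j$ varies by at most $n\delta=\varepsilon$ on $P$.

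Give $P$ the weight $w(P)=n^{13r(P)}$. For $X\subseteq\Omega$, define
$$\Phi(X)=\min\Big\{\sum_{P\in\mathcal P}w(P):\ \mathcal P\text{ is a finite partition of }X\text{ into pieces}\Big\}.$$
Passing to a subset does not increase the weight of a piece, so $\Phi$ is monotone and subadditive. Also $\Phi(\Omega)=n^{O(d)}$, and $\Phi(X)\ge1$ for nonempty $X$.

A *window* is a condition $u_i-u_j\in I$, where $I$ is an interval of length at most $n^5$. A piece *respects* the window if $i$ and $j$ lie in the same component, or if the condition fails throughout the piece.

**Lemma 7.** *Given at most $n^2$ windows, every piece $P$ can be partitioned into finitely many pieces that respect all of them and have total weight at most $1.05\,w(P)$.*

*Proof.* We use induction on $r(P)$. Consider the windows whose two indices lie in different components. There are none if $r(P)=1$. The points satisfying none of them form at most one piece, which respects all the windows and has weight at most $w(P)$.

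Cut the intervals of these windows into subintervals of length at most $\delta$. This partitions the remaining points into at most $n^{12}$ pieces, each with fewer components than $P$. After applying induction to them, their total weight is at most $1.05\,n^{12}n^{-13}w(P)\le0.05\,w(P)$. ∎

**Accounting.** An *attempt* consists of at most two queries, with at most one outcome designated as success. Every other outcome must reduce $\Phi(K)$ to at most $0.95$ times its value before the attempt. Every execution therefore has only $O(d\log n)$ failed attempts. The *cost* of a procedure is the number of queries it makes outside failed attempts. It remains to find an algorithm of cost $O(d\log n)$.

**Lemma 8 (measuring).** *Suppose that the signs of $a_i$ and $a_j$ are known, and that a window $u_i-u_j\in I$ holds throughout $K$. At cost $O(1)$ we can confine $u_i-u_j$ to an interval of length $2\varepsilon$.*

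*Proof.* Apply Lemma 7 to an optimal partition of $K$. On each resulting piece, $u_i-u_j$ varies by at most $\varepsilon$. Choose one of its values on each piece, and let $\theta$ be their weighted median. Two linear queries test whether $|u_i-u_j-\theta|\le\varepsilon$. A negative answer leaves potential at most $0.525\,\Phi(K)$, so this is an attempt. Repeat until it succeeds. ∎

## 6. Subroutines

The algorithm maintains a prefix $[t]$, a basis $B\subseteq[t]$, and a number $\kappa\in[1,e^{n^3}]$. An index $j$ is *resolved* if $a_j$ has constant sign on $K$ and $B$ $\kappa$-covers $j$ throughout $K$. The invariant is that every index in $[t]$ is resolved.

From now on we omit the superscript $B$. Each $z_j$ is a linear form on $K$. Define the *shares* $s_{ji}=|c_{ji}|y_i/z_j$, which sum to $1$ over $i\in B$. For $I\subseteq[n]\times B$, put
$$F_I=\max_{(j,i)\in I}s_{ji},\qquad F_\emptyset=0.$$
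Sets such as $\{F_I\le\theta\}$ are understood as subsets of $K$.

### Separation and stability

**Lemma 9.** *For every $I$ and every $\theta\ge e^{-n^4}/2$,*
$$\Phi\{F_I\le\theta\}+\Phi\{F_I>2\theta\}\le1.05\,\Phi(K).$$

*Proof.* Take an optimal partition of $K$. For each piece and each $j$, take $p$ and $c$ from Lemma 6. For every $i$ with $c_{ji}\ne0$, consider the window
$$|c_{ji}|y_i/(cy_p)\in[e^{-2n^4},\,2d\kappa].$$
By (3), this ratio never exceeds the upper endpoint. Apply Lemma 7 to these windows.

On a resulting piece, each term $|c_{ji}|y_i$ is of one of two kinds. Either its ratio to $y_p$ varies by a factor of at most $e^\varepsilon$, or its share is at most $2de^{-2n^4}$ throughout, by (3). Hence $z_j/y_p$ varies by a factor of at most $e^{2\varepsilon}$.

Every share therefore either stays below $\theta$ or varies by a factor of at most $e^{3\varepsilon}<2$. So no piece meets both sets. ∎

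Call $K$ *stable* if every query has an answer that leaves potential greater than $0.95\,\Phi(K)$. If $K$ is not stable, asking a witnessing query counts as a failed attempt. We can thus make $K$ stable at no cost.

Call $X\subseteq K$ *rare* if $\Phi(X)\le\Phi(K)/10$. Call $I$ *testable* if, for each $0<\theta\le1/(2d)$, some linear form $q$ satisfies
$$\{F_I\le\theta\}\subseteq\{q\ge0\}\subseteq\{F_I\le4n^2\theta\}. \tag{4}$$
Every subset $I$ of $\{j\}\times B$ is testable, using $q=d\theta z_j-\sum_{(j,i)\in I}|c_{ji}|y_i$.

Put $A=8n^2$. The next lemma is a union bound whose loss appears only in the threshold.

**Lemma 10.** *Let $K$ be stable and $\theta\ge e^{-n^4}$. Suppose that, for each $s\le r$, the set $\{F_{I_s}>\theta\}$ is rare and $I_1\cup\dots\cup I_s$ is testable. Then $\{F_{I_1\cup\dots\cup I_r}>A^r\theta\}$ is rare.*

*Proof.* We use induction on $r$, the case $r=0$ being trivial. Let $I$ be the full union and $\theta'=A^{r-1}\theta$. If $\theta'>1/(2d)$, then $A\theta'>1$ and there is nothing to prove.

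Otherwise take $q$ from (4) at threshold $\theta'$. The set $\{q<0\}$ lies in $\{F_I>\theta'\}$, which lies in a union of two rare sets. By stability, $\Phi\{q\ge0\}>0.95\,\Phi(K)$. Hence $\Phi\{F_I\le4n^2\theta'\}>0.95\,\Phi(K)$, and Lemma 9 shows that $\{F_I>8n^2\theta'\}$ is rare. ∎

Call $i$ *$\theta$-heavy for $j$* if $\{s_{ji}>\theta\}$ is not rare. Put
$$\theta_0=A^{-d}/(2d),\qquad\theta_1=e^{-n^4}\le\theta_0.$$
We record two consequences.

* **(H1)** If $K$ is stable, every $j$ has a $\theta_0$-heavy index, which is also $\theta_1$-heavy. Otherwise Lemma 10 would make $\{\max_is_{ji}>1/(2d)\}=K$ rare.
* **(H2)** If $\theta\ge\theta_1$ and $i$ is $\theta$-heavy for $j$, then $\Phi\{s_{ji}\le\theta/2\}<0.95\,\Phi(K)$ by Lemma 9. So the linear query "$s_{ji}>\theta/2$?" is an attempt, with "yes" as success.

### Inserting an index

**Lemma 11.** *We can increase $t$ by one. If $t+1$ is already resolved, this is free and leaves $\kappa$ unchanged. Otherwise it costs $O(1)$ and multiplies $\kappa$ by $4/\theta_0$.*

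*Proof.* Suppose that $j=t+1$ is unresolved, and query its sign. Make $K$ stable, take $i$ from (H1), and ask whether $s_{ji}>\theta_0/2$. Repeat these last three steps until the answer is yes.

Replace $B$ by $B'=(B\setminus\{i\})\cup\{j\}$. Solving for $a_i$ gives
$$z_i^{B'}\le\frac{y_j+z_j^B}{|c_{ji}|}\le\frac{2z_j^B}{|c_{ji}|}\le\frac4{\theta_0}y_i.$$
By (F1), every resolved index remains resolved with the new $\kappa$. The index $j$ is now resolved as well. ∎

### Finding dominant scales

In the next two lemmas, the initially unresolved indices carry nonnegative masses with total $m>0$.

**Lemma 12.** *At cost $O(d)$ we can partition $B$ into classes, find a set $J$ of mass at least $15m/16$, and assign a class $C(j)$ to each $j\in J$, so that on the resulting region:*

*(a) each ratio $y_i/y_{i'}$ within a class varies by a factor of at most $e^{2d\varepsilon}$;*

*(b) $\sum_{i\notin C(j)}s_{ji}\le e^{-2n^3}$ for all $j\in J$.*

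*Proof.* Start with singleton classes and $J=\emptyset$. We merge two classes only after measuring a ratio between them, so (a) always holds. Merging preserves (b). Repeatedly make $K$ stable and act according to one of two cases. If the attempt fails, stabilize again and reconsider the cases.

*Case 1: some unassigned $j$ has $\theta_1$-heavy indices $i,i'$ in different classes.* Ask whether $s_{ji}>\theta_1/2$ and whether $s_{ji'}>\theta_1/2$. By (H2), this is an attempt. On success, $u_i-u_{i'}$ is confined to an interval of length $2\ln(2/\theta_1)\le n^5$. Measure it by Lemma 8 and merge the two classes. There are fewer than $d$ merges.

*Case 2: for every unassigned $j$, all $\theta_1$-heavy indices lie in one class.* By (H1) this class is well defined. Choose a class $C$ for which the corresponding indices $j$ form a set $J'$ with at least $1/d$ of the unassigned mass. Fix $p\in C$. By (a), there are constants $\gamma_j>0$, for $j\in J'$, with
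$$\gamma_jy_p\le\sum_{i\in C}|c_{ji}|y_i\le2\gamma_jy_p.$$

For any $J''\subseteq J'$, the set $I=J''\times(B\setminus C)$ is testable, using
$$q=4n^2\theta\,y_p-\sum_{(j,i)\in I}|c_{ji}|y_i/\gamma_j.$$
Indeed, if $F_I\le\theta\le1/(2d)$, then $z_j\le4\gamma_jy_p$ for $j\in J''$. Each of the at most $n^2$ summands is then at most $4\theta y_p$, so $q\ge0$. Conversely, $q\ge0$ gives $|c_{ji}|y_i\le4n^2\theta\gamma_jy_p\le4n^2\theta z_j$.

Now take $I=J'\times(B\setminus C)$ and $\theta_2=A^{d+n}\theta_1\le1/(2d)$. Apply Lemma 10 first for each $j$ separately, and then across $J'$. It shows that $\{F_I>\theta_2\}$ is rare. Thus asking whether $q\ge0$, at threshold $\theta_2$, is an attempt.

On success, (b) holds for all $j\in J'$ with $C(j)=C$, because $4dn^2\theta_2\le e^{-2n^3}$. Add $J'$ to $J$. After $3d$ successes in Case 2, the unassigned mass is at most $e^{-3}m<m/16$. ∎

### Resolving most indices

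To choose samples deterministically we keep a *ledger*. This is a finite partition of $K$ into pieces $P$, each with a multiplier $\omega_P\ge1$. Its *value* is $\sum_P\omega_Pw(P)$. Initially it consists of the atoms, with multipliers $1$. When $K$ shrinks, we intersect the pieces with $K$, which does not increase the value. Subpieces inherit multipliers.

**Lemma 13 (filtering).** *Let $\kappa'=2d\kappa$ and assume $32\kappa'\le e^{n^3}$. There is a procedure of cost $O(d+m)$ that replaces $\kappa$ by $32\kappa'$, at most triples the value of the ledger, and guarantees one of the following for every input $x$:*

*(i) the indices that $B$ $\kappa'$-covers at $x$, but that remain unresolved, have mass at most $m/8$;*

*(ii) the multiplier of the piece containing $x$ is multiplied by $2^m$.*

*Proof.* Apply Lemma 12, and let $K$ be the resulting region. Choose a representative of each class, and let $p(j)$ represent $C(j)$. For $j\in J$, define the linear form $g_j=\sum_{i\in C(j)}c_{ji}a_i$. By (a) and (b), on $K$ we have
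$$|a_j-g_j|\le e^{-2n^3}z_j,\quad\text{and}\quad z_j/y_{p(j)}\text{ varies by a factor of at most }2. \tag{5}$$
In particular, $g_j/a_j\in[e^{-\varepsilon},e^{\varepsilon}]$ wherever $z_j\le3\kappa'y_j$.

*Choosing the sample.* By (5) and $y_j\le z_j$, the condition $z_j\le3\kappa'y_j$ implies a fixed window for $u_j-u_{p(j)}$. Refine the ledger by Lemma 7 to respect these windows.

For a piece $P$, let $J_P$ be the set of $j\in J$ that are $\kappa'$-covered at some point of $P$. For such $j$, the ratio $y_j/y_{p(j)}$ varies by a factor of at most $e^\varepsilon$ on $P$. Hence $z_j\le3\kappa'y_j$ throughout $P$. Fix $x_P\in P$, and put $v_j=g_j/g_j(x_P)$ for $j\in J_P$.

Draw a sample $R$ of size $100\lceil d+m\rceil$ from $J$, with probabilities proportional to mass. Call $P$ *unlucky* if the conclusion of Lemma 3 fails for $(v_j)_{j\in J_P}$. Multiply the multipliers of the unlucky pieces by $2^m$. In expectation this at most doubles the ledger's value, so we fix an $R$ for which it does. The total increase is a factor of at most $2.1$.

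*The queries.* For each $i\in R$, query the sign of $a_i$ and ask whether $z_i\le3\kappa'y_i$. If so, measure $u_i-u_{p(i)}$ by Lemma 8. Let $K'$ be the resulting region.

*Inference.* If the input $x$ lies in an unlucky piece, (ii) holds. Otherwise let $P$ be its piece and take $T\subseteq R\cap J_P$ from Lemma 3. Every $i\in T$ has been measured. We show that each $j\in J_P$ spanned by $T$ is now resolved.

Write $v_j=\sum_{i\in T}\lambda_iv_i$ with $|\lambda_i|\le1$. Different classes generate independent subspaces, so we may discard all terms with $C(i)\ne C(j)$. Evaluating at $x_P$ gives $\sum\lambda_i=1$.

Take any $x'\in K'$, and put $p=p(j)$ and $\rho=y_p(x')/y_p(x_P)$. For each remaining $i$, the ratio $a_i/y_p$ has the same sign at $x'$, $x$ and $x_P$. It changes by a factor of at most $e^{2\varepsilon}$ between $x'$ and $x$, and at most $e^\varepsilon$ between $x$ and $x_P$. Replacing $a_i$ by $g_i$ at both ends gives $v_i(x')/\rho\in[e^{-5\varepsilon},e^{5\varepsilon}]$. Therefore
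$$v_j(x')\ge(1-6d\varepsilon)\rho\ge\rho/2.$$
So $g_j$ has constant sign on $K'$. By (5),
$$|g_j(x')|\ge\frac{\rho\,|g_j(x_P)|}2\ge\frac{\rho\,z_j(x_P)}{8\kappa'}\ge\frac{z_j(x')}{16\kappa'}.$$
Using (5) again, $a_j$ has the same sign as $g_j$, and $z_j\le32\kappa'y_j$ throughout $K'$. Thus $j$ is resolved.

Every index of $J$ that is $\kappa'$-covered at $x$ belongs to $J_P$. The indices outside $J$ have mass at most $m/16$, and so do the unspanned indices of $J_P$. This proves (i). ∎

## 7. The upper bound in Theorem 1

Query the signs of $a_1,\dots,a_d$, and set $B=[d]$, $t=d$ and $\kappa=1$. For $\ell=L,L-1,\dots,1$, perform the following round, which starts with $[t]=S_\ell$.

1. Give each unresolved $j$ the mass $4^{\ell_j-\ell}$, and let $m_\ell$ be the total. If $m_\ell>0$, apply Lemma 13.
2. Insert the indices of level $\ell-1$, in order, by Lemma 11.

Throughout,
$$\kappa\le(4/\theta_0)^n(64d)^L=e^{O(n^2\log n)},$$
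so the hypotheses on $\kappa$ hold. At the end $t=n$, and all signs are known.

At most $4m_\ell$ indices of level $\ell-1$ are unresolved, so round $\ell$ costs $O(d+m_\ell)$. It remains to bound $\sum_\ell m_\ell$ for a fixed input $x$.

Take the integers $h_j$ from Lemma 5, and put $V_\ell=\sum_{j:\,h_j<\ell}4^{\ell_j-\ell}$. Then
$$m_L+\sum_\ell V_\ell\le\frac43\sum_{j>d}4^{\ell_j-h_j}=O(d\log n).$$
If $h_j\ge\ell$, then some basis in $S_\ell$ $2d$-covers $j$ at $x$. By (F1), $B$ $2d\kappa$-covers $j$ at $x$ at the start of round $\ell$.

Let $\mathcal U$ be the set of rounds in which case (ii) of Lemma 13 occurs. Masses are multiplied by $4$ between rounds, so
$$m_{\ell-1}\le\begin{cases}m_\ell/2+4V_\ell,&\ell\notin\mathcal U,\\ 4m_\ell,&\ell\in\mathcal U.\end{cases}$$
The final multiplier of $x$ is $2^{\sum_{\ell\in\mathcal U}m_\ell}$. It is at most the value of the ledger, which is at most $3^Ln^{O(d)}$. Hence $\sum_{\ell\in\mathcal U}m_\ell=O(d\log n)$. Summing the recurrence gives
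$$\sum_\ell m_\ell\le2m_L+8\sum_\ell V_\ell+8\sum_{\ell\in\mathcal U}m_\ell=O(d\log n).$$

The total cost is therefore $O(d\log n)$, and failed attempts add $O(d\log n)$ queries. Since we can also query all $n$ forms directly, $D(n,d)=O(\min\{n,d\log n\})$. ∎

## 8. The lower bound in Theorem 1

Coordinate forms give $D(n,d)\ge\min\{n,d\}$. For $n\ge d^2$, an arrangement in general position has at least $\binom{n-1}{d-1}\ge n^{(d-1)/2}$ cells, which gives $\Omega(d\log n)$.

It remains to treat large $d$ and $d\le n\le d^2$. We prove that, for an absolute constant $C$,
$$D(n,d)>\min\{0.1\,d\log_2d,\ n/C-2d\}. \tag{6}$$
Together with $D(n,d)\ge d$, this completes Theorem 1. The argument uses Gluskin's method of random polytopes [10]. Let $X$ be the unit ball of $\ell_1^d$.

**Lemma 14.** *There is a constant $C$ such that, for large $d$, $s\ge d$ and $n\ge Cs$, some vectors $a_1,\dots,a_n\in[-1,1]^d$ have the following property. If a polytope $Y\supseteq X$ has at most $s$ vertices and contains $a_j$ or $-a_j$ for every $j$, then $\operatorname{vol}Y>d^{-d/4}$.*

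*Proof.* Consider any $Y\supseteq X$ with at most $s$ vertices and volume at most $d^{-d/4}$. Round its vertices to $\frac1{2d}\mathbb Z^d$, take their convex hull, and dilate by $2$ to obtain $Y'$. Rounding moves each vertex by a vector in $X/4\subseteq Y/4$. Comparing support functions gives $Y\subseteq Y'\subseteq\frac52Y$.

We count the possible $Y'$. The integer polytope $dY'$ contains the Euclidean ball of radius $\sqrt d$ and has volume at most $d^d$. Choose vertices $w_1,\dots,w_d$ greedily, with $w_i$ farthest from the span of its predecessors. Let $\lambda_i$ be that distance, rounded up to an integer. Then $\lambda_1\ge\dots\ge\lambda_d\ge\sqrt d$. The simplex on $0,w_1,\dots,w_d$ lies in $dY'$, so $\prod_i\lambda_i\le d^{O(d)}$. In particular, there are $d^{O(d^2)}$ possible sequences $\lambda$.

A box of any orientation with half-sides $b_k\ge\sqrt d$ contains at most $\prod_k(2b_k+\sqrt d)\le3^d\prod_k b_k$ integer points. Given $\lambda$ and $w_1,\dots,w_{i-1}$, the vertex $w_i$ lies in a known box with half-sides $\lambda_1,\dots,\lambda_{i-1},\lambda_i,\dots,\lambda_i$. It thus has at most $d^{O(d)}\lambda_i^d$ possible values. The product of these bounds over $i$ is $d^{O(d^2)}$.

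Every other vertex then lies in a known box with half-sides $\lambda_1,\dots,\lambda_d$, and has $d^{O(d)}$ possible values. So there are $d^{O(ds)}$ possible polytopes $Y'$.

Choose the $a_j$ independently and uniformly from $[-1,1]^d$. A fixed $Y'$ contains $a_j$ or $-a_j$ with probability at most $2(5/4)^dd^{-d/4}\le d^{-d/5}$. The union bound $d^{O(ds)-dn/5}$ is less than $1$ for large $C$. ∎

To prove (6), we may assume $n/C\ge2d$. Take the vectors of Lemma 14 with $s=\lfloor n/C\rfloor$, regarded as linear forms. Suppose they have a tree whose depth $m$ is at most the right side of (6).

By Hoeffding's inequality and $n\le d^2$, the convex set
$$G=\{x\in[-1,1]^d:\ |a_j\cdot x|\le d^{0.6}\text{ for all }j\}$$
has volume at least $2^{d-1}$. Almost every point reaches one of at most $2^m$ full-dimensional leaves. So the closure of some leaf region meets the cube in a polytope $\Pi$ with at most $m+2d\le s$ facets and with $\operatorname{vol}(\Pi\cap G)\ge2^{d-1-m}$.

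Let $x_0$ be the centroid of $\Pi\cap G$, and put $Y=d^{0.6}(\Pi-x_0)^\circ$, where $^\circ$ denotes the polar. Then $Y$ has at most $s$ vertices. It contains $X$, because $\Pi-x_0\subseteq[-2,2]^d$.

The leaf determines all signs. So for each $j$ there is $\sigma\in\{\pm1\}$ with $\sigma a_j\cdot x\ge0$ on $\Pi$. Then $-\sigma a_j\cdot(x-x_0)\le d^{0.6}$ on $\Pi$, which means $-\sigma a_j\in Y$.

The Blaschke–Santaló inequality [16] states that a convex body $Z$ with centroid at the origin has $\operatorname{vol}Z\cdot\operatorname{vol}Z^\circ$ at most the squared volume of the Euclidean unit ball. That square is at most $(2\pi e/d)^d$. Apply this to $Z=(\Pi\cap G)-x_0$, whose polar contains $(\Pi-x_0)^\circ$. For large $d$ we obtain
$$\operatorname{vol}Y\le d^{0.6d}\,(2\pi e/d)^d\,2^{m+1-d}\le2(\pi e)^dd^{-0.3d}\le d^{-d/4}.$$
This contradicts Lemma 14, and proves (6) and Theorem 1. ∎
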